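\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\bA}{\mathbf A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
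\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ch}{ch}

\title{Fourier-Mukai partners for twisted $D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex variety that is not uniruled. We determine all smooth projective varieties $Y$ for which some algebras of differential operators on $X$ and on $Y$, twisted by complex powers of line bundles, are derived equivalent. They are exactly the varieties obtained from $X$ by a Fourier-Mukai transform along a smooth abelian fibration of a finite \'etale cover. In particular, $X$ and $Y$ have equivalent derived categories of coherent sheaves and a common finite \'etale cover. So Orlov's reconstruction conjecture for $D$-modules holds up to such covers for every non-uniruled projective variety. The proof combines reduction modulo $p$ with the recent solution of the generalised abundance conjecture.
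\end{abstract}

\maketitle

\centerline{\sc Introduction}

\medskip

The derived category of coherent sheaves determines a variety with ample canonical class \cite{BO}, but it does not distinguish an abelian variety from its dual \cite{Mu2}. For $D$-modules the second phenomenon is well understood. Laumon \cite{Lau} and Rothstein \cite{Rot} extended Mukai's transform to them, and Polishchuk and Rothstein \cite{PR} found equivalences between modules over twisted differential operators on dual abelian varieties. Polishchuk's theory of kernel algebras \cite{P} explains these examples by one mechanism: an equivalence of categories of $\OO$-modules carries an algebra of operators on one variety to an algebra of operators on the other.

Much less is known about an equivalence of categories of $D$-modules that is given abstractly. Orlov conjectured that a smooth variety is determined by its derived category of $D$-modules (see \cite{Fav}, \cite{Tik}). Arinkin proved that two abelian varieties with equivalent categories are isomorphic (see \cite{Fav}). Berest and Wilson \cite{BW} settled the case of affine curves, and Tikaradze \cite{Tik} showed that for an affine variety one recovers the cotangent bundle.

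We show that for non-uniruled projective varieties the mechanism of \cite{PR} and \cite{P} accounts for all partners. Call $X$ and $Y$ \emph{dual} if they are quotients, by free actions of a finite group $G$, of two smooth abelian fibrations over the same base, related by a $G$-equivariant relative Fourier-Mukai equivalence (see section \ref{pres-sec}). Our main result, Theorem \ref{main-thm}, says that \emph{if $X$ is not uniruled, then some algebras of twisted differential operators on $X$ and $Y$ are derived equivalent if and only if $X$ and $Y$ are dual}. Here $Y$ is any smooth projective variety, and no condition is imposed on the equivalence. It follows that $D^b(X)\simeq D^b(Y)$ and that $X$ and $Y$ have a common finite \'etale cover. Moreover $X\simeq Y$, unless some finite \'etale cover of $X$ is an abelian scheme of positive relative dimension.

The ``if'' part is proved in section \ref{conv-sec}. It extends the equivalence of \cite{PR} to total spaces of abelian fibrations that need not be isotrivial. The operators involved differentiate along the base as well as along the fibres. (For formal quantizations of Fourier-Mukai transforms see \cite{ABP}.)

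For the ``only if'' part we reduce the kernel modulo $p$, as in \cite{BK} and \cite{Tik}. Its support becomes a correspondence between twisted cotangent bundles, proper over both of them. The kernel need not be holonomic, so this correspondence can have fibres of positive dimension, and the uniform degree bounds of \cite{Bit} do not apply. In section \ref{flat-sec} we show that such a correspondence produces a fibration of the reduction of $X$, on whose fibres the tangent bundle is numerically flat. This gives a nef class on $X$ itself, and generalised abundance together with a lemma of H\"oring \cite{Hor} turns that class into an abelian fibration. In section \ref{red-sec} we prove that the images of simple modules are semihomogeneous along its fibres. In section \ref{class-sec} we identify $Y$ with the corresponding moduli space of semihomogeneous sheaves.

Generalised abundance was conjectured by Lazi\'c and Peternell \cite{LP}, and we quote it from the recent preprint \cite{OAI}. It is used once, in Proposition \ref{nef-prop}. We classify the varieties $Y$, not all the twists on $Y$ that can occur. The ``only if'' part says nothing about two uniruled varieties.

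\medskip

\noindent{\it Conventions and notation}. Varieties are irreducible. All functors are derived, and $\circ$ denotes convolution of kernels, as in \cite{P}. For a sheaf of algebras $\cA$, we write $D(\cA)$ for the dg derived category of quasicoherent modules and $D^b(\cA)$ for its bounded coherent part. A \emph{curve in} $V$ is a nonconstant map to $V$ from a smooth connected projective curve. The letter $H$ denotes an ample class on $X$. In characteristic $p$ differential operators are crystalline and cohomology is $\ell$-adic, with Tate twists omitted.

\section{Preliminaries}

\subsection{Twisted differential operators and kernels}

Let $X$ be a smooth projective complex variety, and let $\lambda=\sum c_i[L_i]\in\Pic(X)\ot\C$. The algebra $\DD_{X,\lambda}$ is glued from local copies of $\DD_X$ by the cocycle $\sum c_i\,d\log g_i$, where $g_i$ are transition functions of $L_i$. By a \emph{tdo} we mean an algebra of this form. The construction makes sense over any ring containing the $c_i$.

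\begin{lem}\label{kernel-lem}
Let $\cA$ and $\cB$ be tdo's on $X$ and $Y$ such that $D^b(\cA)$ and $D^b(\cB)$ are equivalent as $\C$-linear triangulated categories. Then there is an invertible kernel $\KK\in D(\cA\boxtimes\cB^{op})$. Any such kernel is bounded and coherent over both $\OO_X\boxtimes\cB^{op}$ and $\cA\boxtimes\OO_Y$.
\end{lem}

\begin{proof}
The bounded derived category of an abelian category has a unique enhancement \cite{CNS}. So there is a dg equivalence, and it is given by an invertible kernel \cite{To}. For all the algebras considered, the compact objects are the bounded coherent complexes. The diagonal bimodule is coherent over $\OO_X\boxtimes\cA^{op}$, and the equivalence
$$-\circ\KK:D(\OO_X\boxtimes\cA^{op})\to D(\OO_X\boxtimes\cB^{op})$$
sends it to $\KK$. The other assertion is symmetric.
\end{proof}

\subsection{Abelian presentations}\label{pres-sec}

\begin{defi}
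(i) An \emph{abelian presentation} of $X$ consists of a finite \'etale Galois cover $\rho:\wt X\to X$ with group $G$, a smooth projective $G$-variety $S$, and a smooth equivariant morphism $f:\wt X\to S$ whose fibres are abelian varieties (possibly points). Thus $\wt X$ is a torsor under an abelian scheme $A\to S$. We put $\bA=A\times_S\hat A$.

\noindent
(ii) The varieties $X$ and $Y$ are \emph{dual} if they have abelian presentations with the same $G$ and $S$, and there is a $G$-equivariant coherent sheaf on $\wt X\times_S\wt Y$, flat over $\wt Y$, that defines an equivalence $D^b(\wt Y)\to D^b(\wt X)$.
\end{defi}

The elements of $G$ acting trivially on $S$ and by translations on the fibres form a normal subgroup. The presentation is \emph{reduced} if this subgroup is trivial. Dividing by it makes any presentation reduced and does not change the map $X\to S/G$.

\begin{lem}\label{pres-lem}
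(i) A smooth projective family of complex abelian varieties over $\PP^1$ is trivial. Hence, if $X$ is not uniruled, then neither is $S$.

\noindent
(ii) If $X$ and $Y$ are dual, then $D^b(X)\simeq D^b(Y)$, and $X$ and $Y$ have a common finite \'etale cover.
\end{lem}

\begin{proof}
A projective torsor under $A$ is induced from a torsor under some $A[m]$, so a finite \'etale cover of the base trivializes it. Over $\PP^1$ the period map is constant, and (i) follows. The equivalence in (ii) is obtained by descent. The geometric generic fibres are derived equivalent, hence isogenous \cite{Or}. An isogeny between them extends to the abelian schemes over a finite \'etale cover of $S$, and we may assume that both torsors are trivial over this cover.
\end{proof}

\subsection{Semihomogeneous sheaves}

Let $V$ be a torsor under a $d$-dimensional abelian variety $A$ over an algebraically closed field. Then $\bA=A\times\hat A$ acts on isomorphism classes of sheaves on $V$, by translations and tensor products. The space $H_1(\bA)=H_1(A)\oplus H^1(A)$ has a hyperbolic quadratic form, and it acts on $H^*(V)$ by contraction and exterior multiplication. This is the spinor representation. Recall that the annihilator of a nonzero spinor is isotropic, and that a maximal isotropic subspace annihilates a unique line. An abelian subvariety $\Sigma\subset\bA$ is \emph{Lagrangian} if $H_1(\Sigma)$ is maximal isotropic.

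\begin{lem}\label{spin-lem}
Suppose the points of an abelian subvariety $\Sigma\subset\bA$ of dimension at least $d$ fix the class of a coherent sheaf $\FF\ne0$. Then $\Sigma$ is Lagrangian, and $H_1(\Sigma)$ is the annihilator of $\ch(\FF)$.
\end{lem}

\begin{proof}
The action on $\FF$ gives a sheaf on $\Sigma\times V$. The component of its Chern character in $H^1(\Sigma)\ot H^*(V)$ describes the action of $H_1(\Sigma)$ on $\ch(\FF)$. This family becomes constant over a variety $U$ that is dominant and generically finite over $\Sigma$. Since $H^1(\Sigma)\to H^1(U)$ is injective, $H_1(\Sigma)$ annihilates $\ch(\FF)\neq0$.
\end{proof}

Now let $\Sigma$ be Lagrangian, over $\C$. It amounts to an abelian subvariety $A'\subset A$, namely its projection, together with a class in $\mathrm{NS}(A')\ot\Q$. A \emph{sheaf of type $\Sigma$} is the direct image of a simple semihomogeneous bundle of this slope on an $A'$-orbit. We use the following facts from \cite{Mu1} (see also \cite{Or}, \cite{PLI}). Sheaves of type $\Sigma$ exist, and they are direct images of line bundles from isogenous covers of $A'$-orbits. They are stable, and they form a single $\bA$-orbit with stabilizer $\Sigma$. Each has $\dim\Ext^1(E,E)=d$, and nonisomorphic ones are orthogonal.

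\begin{prop}\label{moduli-prop}
Consider an abelian presentation of $X$ and a $G$-invariant Lagrangian abelian subscheme $\Sigma\subset\bA$.

\noindent
(i) The sheaves of type $\Sigma$ on the fibres of $f$ are parametrized by a projective $\bA/\Sigma$-torsor $\wt Y^+\to S$ with an action of $G$. The twisted universal sheaf $\EE$ defines an $S$-linear equivalence from the twisted derived category of $\wt Y^+$ to $D^b(\wt X)$. Its support is a smooth family of abelian varieties over $\wt Y^+$.

\noindent
(ii) Suppose that $\chi(\rho^*\epsilon\ot\EE_y)=\pm1$ for some $\epsilon\in K_0(X)$. Then $G$ acts freely on $\wt Y^+$, the sheaf $\EE$ can be chosen untwisted and equivariant, and $Y^+=\wt Y^+/G$ is dual to $X$.
\end{prop}

\begin{proof}
(i) \'Etale locally on $S$ a sheaf of type $\Sigma$ extends to a family, because the orbit, the isogeny and the line bundle defining it extend. Acting on this family embeds $\bA/\Sigma$ in the relative moduli space of semistable sheaves \cite{Sim}. By the formula for $\Ext^1$ this is an isomorphism onto an open and closed subscheme. These subschemes glue to $\wt Y^+$. The sheaves $\EE_y$ on $\wt X$ are simple, pairwise orthogonal, and invariant under tensoring with $\omega_{\wt X}$. So $\EE$ gives an equivalence, by the criterion of Bondal, Orlov and Bridgeland in its twisted form \cite{Cal}.

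(ii) Suppose $\sigma\in G$ fixes $y$. Then the simple sheaf $\EE_y$ descends to the free quotient $\wt X/\langle\sigma\rangle$, so the order of $\sigma$ divides $\chi(\rho^*\epsilon\ot\EE_y)$. Thus $\sigma=1$. The determinant of the direct image of $\rho^*\epsilon\ot\EE$ is a $G$-equivariant line bundle of weight $\pm1$ on the moduli stack. Twisting $\EE$ by this bundle or by its inverse gives the required sheaf.
\end{proof}

\section{From coherent sheaves to $D$-modules}\label{conv-sec}

\subsection{Unipotent kernels}\label{unip-sec}

Fix an abelian presentation of $X$. Call a vector bundle on $X$ \emph{basic} if it is pulled back from the stack $[S/G]$. Let $\UU_X\subset D(\OO_{X\times X})$ be the localizing subcategory generated by the sheaves $\Delta_*U$ with $U$ basic. It is closed under convolution, and its objects are supported on the diagonal. The right adjoint $\Gamma_\UU$ to its inclusion is lax monoidal, so it takes algebras to algebras. It commutes with colimits, since the generators are compact.

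The bundle $T_X$ is an extension of two basic bundles, coming from $T_S$ and $\operatorname{Lie}A$. Hence every tdo on $X$ lies in $\UU_X$. If $X$ and $Y$ are dual, the equivalence $\Psi:D(\OO_Y)\to D(\OO_X)$ is linear over $[S/G]$. So conjugation by $\Psi$ identifies $\UU_Y$ with $\UU_X$.

\subsection{Transform of the algebra of differential operators}

Let $n=\dim X$. For a vector bundle $V$ on $X$, the functor $W\mapsto W\ot V$ from complexes of vector spaces has the left adjoint $R\Gamma(X,V^\vee\ot\omega_X[n]\ot-)$. The resulting monad is the kernel algebra
$$\mathcal T_V=V\boxtimes(V^\vee\ot\omega_X)[n].$$
It depends only on the object $V$ of the dg category.

\begin{lem}\label{Sato-lem}
The local cohomology of $\mathcal T_V$ along the diagonal is the algebra $\Diff(V)$ of differential operators on $V$. Hence $\Gamma_\UU\mathcal T_V\simeq\Gamma_\UU\Diff(V)$.
\end{lem}

\begin{proof}
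On the level of sheaves this is Sato's description of differential operators: a local cohomology class acts on $V$ by the residue pairing. This action is the restriction of the action of $\mathcal T_V$ on $V$, which is given by the trace map. So the isomorphism is multiplicative.
\end{proof}

\begin{thm}\label{conv-thm}
If $X$ and $Y$ are dual, then $D^b(\DD_X)\simeq D^b(\DD_{Y,\mu})$ for some $\mu\in\Pic(Y)\ot\Q$.
\end{thm}

\begin{proof}
Choose a line bundle $L$ on $X$ with $L^{-1}$ sufficiently ample, and put $V=\Psi^{-1}(L)$. For all $y$ the space $\Ext^*(V,\OO_y)=H^*(L^{-1}\ot\Psi\OO_y)$ is concentrated in degree $0$. So $V$ is a vector bundle, say of rank $r$.

The functor $\Psi$ restricts to equivalences between the fibres over $S$, which have a common dimension $d$. Hence $H^*(\wt Y_s,\mathcal End\,V)$ has total dimension $2^d$. All of it comes from the summand $\OO$, so the traceless part $\mathcal End_0V$ has no cohomology on the fibres. Therefore $H^*(Y,\mathcal End_0V\ot U)=0$ for every iterated extension $U$ of basic bundles. The local Ext's between sheaves on the diagonal only add factors $\Lambda^iT_Y$, and we obtain
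$$\Gamma_\UU\,\Delta_*(\mathcal End_0V\ot\operatorname{Sym}^jT_Y)=0.$$

It follows that $\cB=\Gamma_\UU\Diff(V)$ is a subalgebra of $\Diff(V)$ whose symbols form $\operatorname{Sym}T_Y\cdot\mathrm{id}_V$. Its operators of order at most $1$ form a Lie algebroid that is an extension of $T_Y$ by $\OO_Y$ and generates $\cB$. This algebroid acts on $\det V$, with $1$ acting as $r$. Thus $\cB\simeq\DD_{Y,\mu}$ for $\mu=[\det V]/r$.

By Lemma \ref{Sato-lem}, conjugation by $\Psi$ takes $\cB=\Gamma_\UU\mathcal T_V$ to $\Gamma_\UU\mathcal T_L=\Diff(L)$. Conjugate kernel algebras have equivalent derived categories of modules (cf.\ \cite[Thm.~2.5.1]{P}). It remains to pass to compact objects and to note that $\Diff(L)$ is Morita equivalent to $\DD_X$.
\end{proof}

\begin{ex}
For any abelian scheme $A$ over a smooth projective base, the category of $D$-modules on the total space of $A$ is derived equivalent to a category of twisted $D$-modules on the total space of $\hat A$.
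\end{ex}

\section{Tangentially flat fibrations}\label{flat-sec}

In this section $X$ is a smooth projective variety of dimension $n$ over an algebraically closed field $k$.

\subsection{Tangentially flat curves}

A vector bundle is \emph{numerically flat} if it and its dual are nef. On a smooth projective curve such bundles form a Tannakian category closed under extensions \cite{Lan}. Over $\ov{\mathbb F}_p$ each of them becomes trivial on a finite cover \cite{LS}.

\begin{defi}
A curve $\nu:C\to X$ is \emph{tangentially flat}, or \emph{t-flat}, if $\nu^*T_X$ is numerically flat. A closed subset of $X$ is t-flat if all curves in it are t-flat.
\end{defi}

For a rational map $\phi:X\dashrightarrow\PP^r$ we denote by $\phi[x]$ the fibre over $x$ of the closure of its graph.

\begin{lem}\label{jet-lem}
Let $C$ be a t-flat curve, and let $\phi$ be given by nonzero sections $s_0,\dots,s_r$ of a line bundle $D$. Then $D\cdot C\ge0$. If $D\cdot C=0$, then $\phi[x]$ is the same for all points $x$ in the image of $C$.
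\end{lem}

\begin{proof}
The bundle of jets $J^m(D)|_C$ is filtered by the bundles $\operatorname{Sym}^j\Omega_X\ot D|_C$. If $D\cdot C<0$, it has no sections. Then all jets of $s_0$ vanish along $C$, which is impossible.

If $D\cdot C=0$, then the algebra $J^m(\OO)|_C$, the module $J^m(D)|_C$ and the jets of the $s_i$ belong to the Tannakian category. The fibre functors at two points are isomorphic on the subcategory that these objects generate. So for $x,x'$ on $C$ there is an isomorphism between the $m$-th infinitesimal neighbourhoods of $x$ and $x'$ in $X$ that preserves $(s_0,\dots,s_r)$ up to a common unit.

Given $t\in\phi[x]$, choose a formal arc at $x$ along which $\phi$ tends to $t$. Take $m$ larger than the least order of vanishing of the $s_i$ on this arc. Transport its $m$-jet to $x'$ and extend it to an arc. Along the new arc $\phi$ again tends to $t$.
\end{proof}

\begin{lem}\label{fib-lem}
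Let $T$ be a closed subvariety of the Chow variety of $d$-cycles on $X$, all of whose members are t-flat. Suppose a dense open set $X^\circ$ is a union of irreducible members, and each point of $X^\circ$ lies on only one member. Then the supports of the members are the fibres of a morphism $\phi:X\to\PP^r$.
\end{lem}

\begin{proof}
We may assume $d>0$. The incidence variety $U\subset X\times T$ is bijective over $X^\circ$. Compose a projective embedding of $T$ with a power of Frobenius, if necessary. This gives a rational map $\phi$, regular on $X^\circ$, whose graph has closure homeomorphic to $U$. Let $D$ be the line bundle of its linear system without fixed part.

The bundle $D$ is trivial on the members in $X^\circ$, so $D\cdot H^{d-1}\cdot U_t=0$ for all $t$. By Lemma \ref{jet-lem}, $D$ is nef on $U_t$, and hence numerically trivial there. Since $U_t$ is connected, the same lemma shows that $\phi[x]$ is constant along $U_t$. So any two members that meet have the same support. Only finitely many cycles have a given support and degree. Thus $U\to X$ is finite, and $\phi$ is regular by Zariski's main theorem.
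\end{proof}

We need the following two results over $\C$.

\begin{thm}[\cite{OAI}]\label{GA-thm}
Suppose $K_X$ is pseudoeffective, $L$ is a nef $\Q$-divisor, and $K_X+L$ is nef. Then $K_X+L$ is numerically equivalent to a semiample $\Q$-divisor.
\end{thm}

\begin{lem}[\cite{Hor}]\label{Hor-lem}
Let $h:X\to S_0$ be an equidimensional morphism onto a normal variety, with connected t-flat fibres. Then there is a finite \'etale cover $X'\to X$ such that the Stein factorization $X'\to S'$ of $X'\to S_0$ is an abelian scheme.
\end{lem}

\begin{prop}\label{nef-prop}
Let $X$ be a non-uniruled complex variety. Let $\Theta$ be a nef $\Q$-divisor such that every curve with $\Theta\cdot C=0$ is t-flat. Then $X$ has a reduced abelian presentation for which $X\to S/G$ contracts all such curves.
\end{prop}

\begin{proof}
We may assume that $\Theta$ is integral. If $\Theta\cdot C=0$, then $K_X\cdot C=0$. So $K_X+(n+1)\Theta$ is nef by the cone theorem, and $K_X+(n+2)\Theta$ vanishes on exactly the same curves as $\Theta$. The class $K_X$ is pseudoeffective by \cite{BDPP}. By Theorem \ref{GA-thm}, these curves are the curves contracted by a morphism $h:X\to S_0$ with connected fibres onto a normal projective variety.

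Apply Lemma \ref{fib-lem} to the closure of the family of general fibres of $h$. The bundle $D=\phi^*\OO(1)$ is trivial on the generic fibre of $h$. So $D^{-1}\ot h^*L$ has a section for $L$ sufficiently ample. By Lemma \ref{jet-lem}, $\phi$ contracts every curve contracted by $h$. Hence $h$ is equidimensional.

Let $\wt X$ be the Galois closure of the cover in Lemma \ref{Hor-lem}, and let $\wt X\to S$ be the Stein factorization of $\wt X\to S_0$. Since $\wt X$ is smooth over $S'$, this is an abelian presentation, and $S/G=S_0$.
\end{proof}

\begin{rem}
For $X$ of general type, Theorem \ref{GA-thm} follows from the basepoint-free theorem. For surfaces, and for threefolds of positive Kodaira dimension, it is proved in \cite{LP}.
\end{rem}

\subsection{Proper correspondences between twisted cotangent bundles}

Let $Y$ be another smooth projective variety of dimension $n$. Let $\pi:M\to X$ and $N\to Y$ be torsors under $\Omega_X$ and $\Omega_Y$. For a curve $C$ in $X$ we put $M_C=C\times_XM$.

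\begin{lem}\label{cot-lem}
Let $Z_0\subset M\times N$ be a closed subvariety, proper over both factors, and let $W$ be the closure of its image in $X\times Y$. Suppose $\dim Z_0=\dim W+n$. Then $\Omega_X$ is nef on the fibres of $W\to Y$, and $\Omega_Y$ is nef on the fibres of $W\to X$. In particular, these fibres contain no rational curves.
\end{lem}

\begin{proof}
The maps from $Z_0$ to $M\times_XW$ and to $W\times_YN$ are proper and affine, hence finite. They are surjective by the dimension assumption. Let $C$ be a curve in the fibre $W_y$. Choose a component of $C\times_WZ_0$ that maps onto $M_C$. It has dimension $n+1$ and is finite over $C\times N_y$, so its fibres over $N_y$ are complete curves. Thus $M_C$ is covered by complete curves.

After replacing $C$ by a finite cover, $M_C$ is the total space of $\Omega_X|_C$. If this bundle were not nef, then on a further cover it would have a quotient line bundle of negative degree. But the only complete curve in the total space of such a line bundle is the zero section. Finally, on the normalization of a rational curve $\Omega_X$ maps nontrivially to $\OO(-2)$, so it is not nef.
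\end{proof}

Now let $Z\subset M\times N$ be closed, proper and surjective over both factors, with connected fibres $Z_\eta\subset M$ for $\eta\in N$. Let $\RR_m\subset M\times M$ be the set of pairs joined by a chain of $m$ such fibres. It is proper over both factors. The union of the $\RR_m$ is an equivalence relation. The next lemma is a version of Campana's quotient theorem \cite{Cam}. We include the argument, since $M$ is not complete.

\begin{lem}\label{Cam-lem}
There are a dense open set $M^\circ\subset M$ and a flat proper morphism $\theta:M^\circ\to Q$ onto a quasiprojective variety, whose fibres are irreducible equivalence classes. Moreover, $M^\circ\times_QM^\circ\subset\RR_m$ for some $m$.
\end{lem}

\begin{proof}
Consider irreducible families of distinct complete $d$-cycles $V_t\subset M$, with irreducible general member, that cover a dense subset of $M$ and satisfy $V_t\times V_t\subset\RR_m$ for some fixed $m$. The points of $M$ form one such family. Take one with $d$ maximal, and take its closure in the Chow variety of a compactification of $M$. Since $\RR_m$ is proper over $M$, a limit cycle that meets $M$ lies in $M$. Let $T$ parametrize the members of the closure that lie in $M$. The incidence variety $V\subset M\times T$ is then proper and surjective over $M$.

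Suppose that $Z_\eta$ meets $V_t$ but is not contained in it. The finite part of the Stein factorization of $V\to M$ is universally open, since $M$ is normal. So each connected component of the preimage of $Z_\eta$ in $V$ maps onto $Z_\eta$. It follows that $(t,t)$ is not isolated in the fibre over $t$ of the closed set
$$\RR'=\{(t,t')\ :\ (V_t\times V_{t'})\cap\RR_1\neq\emptyset\}.$$
If this happens for a dense set of $t$, then some component $\RR''$ of $\RR'$ strictly contains the diagonal. Let $t'$ run through a component of a general fibre of $\RR''\to T$. The cycles $V_{t'}$ sweep out a variety of dimension greater than $d$, any two points of which are related by $\RR_{3m+2}$. These varieties cover a dense subset of $M$, contradicting the maximality of $d$.

So for $t$ in a dense open set $T^\circ$, the member $V_t$ is an irreducible equivalence class and meets no other member. The union $M^\circ$ of these members is open, and $V\to M$ is finite and bijective over it. We take for $Q$ a dense open subset of a Frobenius twist of $T^\circ$, and shrink $M^\circ$ accordingly.
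\end{proof}

\begin{prop}\label{leaf-prop}
Suppose that $k=\ov{\mathbb F}_p$ and $K_X$ is pseudoeffective. Then there is a morphism $\phi:X\to\PP^r$ with t-flat fibres such that $\phi\pi$ contracts the fibres of $\theta$.
\end{prop}

\begin{proof}
Let $d$ be the dimension of the fibres of $\theta$. We may assume $d>0$. Each fibre $F$ is finite over $X$. We will use the following rigidity property: if one member of an irreducible family of curves in $M$ lies in a fibre of $\theta$, then so does a general member.

\emph{Step 1. The bundle $T_X$ is numerically flat on $F$.} Let $C$ be a curve in $F$. Then $M_C$ has a section, so it is the total space of $\Omega_X|_C$. Suppose $T_X|_C$ is not nef. After a finite cover, $\Omega_X|_C$ contains a line bundle of positive degree. After a further Frobenius pull-back it has a section $u\neq0$ with a zero. The curves $cu$, for $c\in k$, all meet $F$, so by rigidity a general one lies in $F$. This contradicts the finiteness of $F\to X$.

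Thus $T_X$ is nef on $F$. On the other hand, the sets $\pi(F)$ cover a dense subset of $X$, so $K_X\cdot H^{d-1}\cdot\pi_*F\ge0$. Hence $K_X$ is numerically trivial on $F$, and the claim follows.

\emph{Step 2. For $\xi\in M^\circ$, the image $\pi(F_\xi)$ of the fibre through $\xi$ depends only on $x=\pi(\xi)$.} Let $x'\in\pi(F_\xi)$. Choose a curve $C$ in $F_\xi$ passing through $\xi$ and through a point over $x'$. Since $k=\ov{\mathbb F}_p$, after a finite cover we have $M_C\simeq C\times M_x$. By rigidity, $x'\in\pi(F_{\xi'})$ for general $\xi'\in M_x$. This is a closed condition on $\xi'\in M^\circ$, because $\theta$ is proper. So it holds for all $\xi'\in M_x\cap M^\circ$.

\emph{Step 3.} By Step 2, the sets $\pi(F)$ partition the open set $X^\circ=\pi(M^\circ)$. Let $T$ be the closure of the family of cycles $\pi_*F$. An arc centred in $X^\circ$ lifts to $M^\circ$, and $\theta$ is flat. So each point of $X^\circ$ lies on only one member of $T$.

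The closure of $M^\circ\times_QM^\circ$ in $M\times M$ is irreducible of dimension $2n+d$ and proper over both factors. The closure $W$ of its image in $X\times X$ has dimension $n+d$. Every member $U_t$ of $T$ lies in a fibre of $W$, so $\Omega_X$ is nef on $U_t$ by Lemma \ref{cot-lem}. Since $K_X\cdot H^{d-1}\cdot U_t=0$, the member $U_t$ is t-flat. Now apply Lemma \ref{fib-lem}.
\end{proof}

\section{Reduction of the kernel modulo $p$}\label{red-sec}

From now on $X$ is a non-uniruled smooth projective complex variety of dimension $n$, and $Y$, $\cA$, $\cB$, $\KK$ are as in Lemma \ref{kernel-lem}. Let $\Phi:D(\cB)\to D(\cA)$ be the corresponding equivalence.

\subsection{The support of the kernel}\label{supp-sec}

These data, together with the inverse kernel, descend to a finitely generated subring $R\subset\C$ containing $1/2$. We enlarge $R$ whenever finitely many new objects are introduced. In this way we may assume that they are defined over $R$, and that cohomology sheaves, good filtrations and irreducible components are compatible with base change.

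A \emph{reduction} is a homomorphism $R\to k=\ov{\mathbb F}_p$. We extend it to a place of $\C$ with values in $k$, so that every complex subvariety has a specialization. By semicontinuity, $K_{X_k}$ is pseudoeffective.

By \cite[\S2]{BMR}, $\cA_k$ is an Azumaya algebra of rank $p^{2n}$ over a torsor $M$ under the cotangent bundle of the Frobenius twist of $X_k$. We identify this twist with $X_k$ by the standard semilinear isomorphism. In the same way $\cB_k$ gives $N\to Y_k$. Let $Z\subset M\times N$ be the support of $\KK_k$. For $\eta\in N(k)$, let $P_\eta$ be the image under $\Phi$ of the simple $\cB_k$-module supported at $\eta$. The $P_\eta$ are pairwise orthogonal and have only scalar endomorphisms.

\begin{lem}\label{supp-lem}
(i) The set $Z$ is proper and surjective over $M$ and $N$. The fibre $Z_\eta$ is the support of $P_\eta$, and it is connected. Also, $\dim Y=n$.

\noindent
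(ii) There are classes $\kappa\in H^*(X,\Q)$ and $\epsilon\in K_0(X)$, independent of the reduction and with $\kappa$ algebraic, such that $P_\eta$, viewed as a complex of $\OO$-modules, satisfies
$$\ch(P_\eta)=p^n\kappa,\qquad \chi(\epsilon\ot P_\eta)=p^n.$$
\end{lem}

\begin{proof}
(i) By Lemma \ref{kernel-lem}, $Z$ is finite over $X_k\times N$ and over $M\times Y_k$. The fibre of $\KK_k$ at $\eta$ is a direct sum of copies of $P_\eta$, which is nonzero and indecomposable. The same holds for the fibres over $M$. Since $\omega_M$ is trivial, Serre duality shows that the top degree of $\Ext^*(P_\eta,P_\eta)$ is $2n$. For a simple $\cB_k$-module this degree is $2\dim Y$.

(ii) The Grothendieck groups of $\OO_X\boxtimes\cB^{op}$ and of $\cA$ are generated by induced modules. Write $[\KK]$ as the class induced from an element of $K_0(X\times Y)$, and let $\kappa$ be the Chern character of the restriction of this element to $X\times\{y\}$. Write $[\Phi(\cB)]=[\cA\ot\epsilon^\vee]$. Both formulas follow because simple $\cB_k$-modules have dimension $p^n$.
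\end{proof}

We compare $Z$ with characteristic cycles by the method of Bitoun \cite{Bit}. Filter the cohomology sheaves of $\KK$ by dimension, as modules over $\OO_X\boxtimes\cB^{op}$. Let $\KK_i$ be the resulting pure subquotients, of dimension $j_i$, and let $\Lambda_i$ be their characteristic cycles in $X\times T^*Y$.

Purity is equivalent to the vanishing of the sheaves $\mathcal Ext^l(\mathcal Ext^l(\KK_i,\cdot),\cdot)$, taken with values in the algebra, for all $l$ other than the codimension. This condition persists under reduction, and it is not affected by passing from an Azumaya algebra to its centre (see \cite[\S3]{Bit}). So $\KK_{i,k}$ is a pure sheaf of dimension $j_i$ on $X_k\times N$.

Scaling the class of the torsor degenerates the projective completion $\ov N$ to the projective completion of $T^*Y_k$. A good filtration degenerates $\KK_{i,k}$ to a sheaf with the same cycle as the Frobenius direct image of $\operatorname{gr}\KK_{i,k}$. Therefore
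\begin{equation}\label{deg-eq}
\text{the closure of the cycle of }\KK_{i,k}\text{ degenerates to }p^{j_i}\,\ov\Lambda_{i,k}.
\end{equation}

For an irreducible component $Z_1$ of $Z$, let $N_1$ denote its image in $N$. By its \emph{general fibre} we mean a general fibre of $Z_1\to N_1$.

\begin{lem}\label{class-lem}
There is a finite set $\mathcal C$ of effective curve classes on $X$ with the following property. For every reduction and every component $Z_1$ of $Z$, there is a subset $\mathcal C(Z_1)\subset\mathcal C$ such that a morphism $X_k\to\PP^r$ contracts the components of the general fibre of $Z_1$ if and only if it contracts the classes in $\mathcal C(Z_1)$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be an ample class on the completion of $T^*Y$, equal to the divisor at infinity plus a class from $Y$. The same expression is ample on $\ov N$. Let $\mathcal C$ consist of the direct images in $X$ of the curve classes $\ov\Lambda\cdot\mathcal H^a\cdot H^b$, where $\Lambda$ is a component of some $\Lambda_i$.

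Suppose the general fibre of $Z_1$ has dimension $e>0$ (otherwise take the empty subset). The image $Z_1'$ of $Z_1$ in $X_k\times N$ is an associated subvariety of a cohomology sheaf of $\KK_k$. Hence it is a component of the support of some $\KK_{i,k}$. The direct image in $X_k$ of $\ov{Z_1'}\cdot\mathcal H^{\dim N_1}\cdot H^{e-1}$ is a positive multiple of the class of the general fibre of $Z_1'$ cut by $H^{e-1}$. By \eqref{deg-eq} it is also a nonnegative combination of classes in $\mathcal C$. Let $\mathcal C(Z_1)$ consist of those classes that occur.
\end{proof}

\subsection{Choice of an abelian presentation}

Consider a reduced abelian presentation of $X$ of relative dimension $d$, defined over $R$, with $|G|$ invertible in $R$. Put $\wt M=M\times_{X_k}\wt X_k$.

\begin{lem}\label{base-lem}
There is a proper $G$-equivariant map $\wt M\to\wt B$ onto a variety that is affine over $S_k$, with irreducible fibres over $S_k$. The fibres of $\wt M\to\wt B$ are irreducible of dimension $d$, and $G$ acts faithfully on $\wt B$.
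\end{lem}

\begin{proof}
Let $\wt B$ be the relative spectrum of the direct image of $\OO_{\wt M}$. We work \'etale locally on $S_k$, so that $\wt X=A$ and $\Omega_{\wt X}$ is an extension of trivial bundles. Multiplication by $p$ kills $H^1(A,\OO)$, so $[p^2]^*\wt M$ is a trivial affine bundle. Thus $\wt M=(A\times\mathbb A^n)/A[p^2]$ for some action of $A[p^2]$ on $\mathbb A^n$ by affine transformations, and $\wt B=\mathbb A^n_S/A[p^2]$. This proves everything except faithfulness.

Suppose $\sigma\in G$ acts trivially on $\wt B$. Then it acts trivially on $S_k$. Lift its action on $\wt M_s$ to $A_s\times\mathbb A^n$. The resulting affine transformation of $\mathbb A^n$ preserves all orbits of $A_s[p^2](k)$, so it is given by an element of this group. Hence its linear part is trivial on the quotient $\Omega_{A_s,0}$. The order of $\sigma$ is prime to $p$, so $\sigma$ acts on the fibres by translations, over $k$ and over $\C$. Since the presentation is reduced, $\sigma=1$.
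\end{proof}

Put $B=\wt B/G$. A complete connected subset of $M$ that is contracted in $S_k/G$ is also contracted in $B$. We call a reduction \emph{good} for the presentation if, for general $\eta\in N$, the set $Z_\eta$ lies over a single point $b(\eta)\in B$, and the map $\eta\mapsto b(\eta)$ is dominant.

\begin{prop}\label{good-prop}
There is a reduced abelian presentation of $X$ whose good reductions are Zariski dense in $\Spec R$.
\end{prop}

\begin{proof}
For each subset of $\mathcal C$ that is contracted by $X\to S/G$ for some reduced presentation, choose one such presentation. Enlarge $R$ for this finite list. It suffices to show that every reduction is good for one of them.

Apply Lemma \ref{Cam-lem} and Proposition \ref{leaf-prop} to $Z$, and let $\Theta_k=\phi^*\OO(1)$. This class need not lift to $X$. Instead, define $\Theta\in N^1(X)_\Q$ by
$$\Theta\cdot C=\Theta_k\cdot C_k,$$
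where $C_k$ is the specialization of a $1$-cycle $C$ on $X$. This is well defined, because numerical and homological equivalence agree for $1$-cycles over $\C$ \cite{Lie}. The class $\Theta$ is nef. If $\Theta\cdot C=0$ for a curve $C$, then $C_k$ is t-flat. So is $C$, since a bundle with nef specialization is nef. By Proposition \ref{nef-prop}, one of the presentations on our list contracts all classes of $\mathcal C$ on which $\Theta$ vanishes. Fix this presentation.

Let $Z_1$ be a component of $Z$ that meets $M^\circ\times N$. Its general fibre lies in a fibre of $\theta$, so $\Theta$ vanishes on $\mathcal C(Z_1)$. By Lemma \ref{class-lem}, the components of this general fibre are contracted in $B$. Thus they are contracted by the map from $M^\circ$ onto its image $B_1\subset Q\times B$.

Call a component of $Z$ \emph{horizontal} if its part over $M^\circ$ dominates $B_1$. Such components exist, since $Z\to M$ is surjective. Let $M^1\subset M^\circ$ be the preimage of a dense open subset of $B_1$ that is met only by horizontal components. Choose a horizontal $Z_1$ with $N_1$ maximal, and let $\eta\in N_1$ be general.

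The set $Z_\eta$ meets $M^1$. A component of $Z_\eta$ that meets $M^1$ belongs to some horizontal $Z_2$, and then $N_2\supset N_1$, so $N_2=N_1$. It is therefore a component of the general fibre of $Z_2$, and it is contracted in $B_1$. Since $Z_\eta$ is connected, it lies over a single point of $B_1$. Now a component of $Z$ that maps onto $N$ meets $Z_\eta$, so it is horizontal. By maximality $N_1=N$, and the reduction is good.
\end{proof}

We fix this presentation. Good reductions remain dense when $R$ is enlarged, and below we consider only good reductions.

\subsection{Images of simple modules}

Choose a dense open set $N^\circ\subset N$ on which $b$ is defined, has fibres of dimension $d$, and takes values in the locus where $\wt B\to B$ is a $G$-torsor. For $\eta\in N^\circ$, the complex $\rho^*P_\eta$ is a sum of $|G|$ complexes supported on different fibres of $\wt M\to\wt B$. We call these summands \emph{point objects}. They are pairwise orthogonal, and they are parametrized by the $G$-torsor $\wt N\to N^\circ$ induced from $\wt B\to B$.

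Fix $s\in S(k)$. We construct an action of $\bA_s$ on complexes of modules supported over $s$. Let $I\subset\OO_{S_k,s}$ be generated by the $p$-th powers of the elements of a large power of the maximal ideal. The pull-back of $\cA_k$ restricts to a tdo $\cA_I$ on the thickened fibre $\wt X_I$. We choose $I$ so small that all point objects over $s$ come from $D^b(\cA_I)$.

A high power of the Frobenius of $\Spec\OO/I$ factors through the closed point. So the Verschiebung gives a homomorphism $\bA_s\times\Spec\OO/I\to\bA$ that lifts multiplication by a power of $p$. It assigns to $a\in\bA_s$ a section $u$ of $A$ and a line bundle $\mathcal L$ on $\wt X_I$. The bundle $\mathcal L^p$ has a canonical connection with zero $p$-curvature. By the theorem of the cube, for any line bundle $L$ the bundle $t_{pu}^*L\ot L^{-1}$ differs from $(t_u^*L\ot L^{-1})^p$ by the $\binom p2$-th power of a bundle from the base. So it is a $p$-th power, in a family over $\bA_s$. Hence the translation $t_{pu}$ lifts to an automorphism of $\cA_I$.

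Two such lifts differ by a global closed $1$-form. Since $\bA_s$ is complete, the family of lifts normalized at $a=0$ respects the group law. We get an action
$$a*P=t_{pu}^*P\ot\mathcal L^p.$$
On the underlying sheaves on $\wt X_s$, the element $a$ acts in the usual way as $qa$, for a fixed power $q$ of $p$. Each of these functors extends to the henselization at $s$, by lifting $u$ and $\mathcal L$. So it preserves Ext groups of modules on $\wt X_k$.

The induced action of $A_s$ on $\wt M_s$ has complete $d$-dimensional orbits. Therefore these orbits are the fibres of $\wt M_s\to\wt B_s$. The dimension count in the next proof is the one familiar for coherent sheaves on abelian varieties (cf.\ \cite{Mu1}, \cite{dJO}).

\begin{prop}\label{orbit-prop}
(i) Let $P$ be a point object supported on a fibre $F$. The set of $a\in\bA_s$ for which $a*P$ is a point object is open, and it maps algebraically onto the set of point objects supported on $F$. The identity component $\Sigma_P$ of the stabilizer of $P$ is Lagrangian.

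\noindent
(ii) The variety $\wt N$ and its general fibres over $S_k$ are irreducible. There is a $G$-invariant section $v_k$ of $R^*f_*\Q_\ell$ such that a general point object $P$ has class $p^nv_k$ in $H^*(\wt X_s)$. The annihilator of $v_k$ is $H_1(\Sigma_P)$.
\end{prop}

Here the class of $P$ is the alternating sum of the Chern characters of the sheaves $\mathfrak m_s^i\mathcal H^j(P)/\mathfrak m_s^{i+1}\mathcal H^j(P)$ on $\wt X_s$. We call these sheaves the \emph{layers} of $P$.

\begin{proof}
(i) The complexes $\Phi^{-1}\rho_*(a*P)$ form a coherent family with support proper over $\bA_s$. The member at $a=0$ is a simple module, so the same is true for nearby members. This proves openness and algebraicity. The point objects supported on $F$ form a $d$-dimensional family. So the stabilizer is a closed subgroup of dimension at least $d$. The group $q\Sigma_P=\Sigma_P$ fixes the classes of the layers, so it is Lagrangian by Lemma \ref{spin-lem}.

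Let $P'$ be another point object supported on $F$. For some $a\in A_s$ the supports of $P'$ and $a*P$ meet, and then $R\mathcal Hom_{\cA}(P',a*P)\ne0$. Consider the direct image of this complex on the Frobenius twist of $\wt X_k$. The action of $\hat A_s$ on $a*P$ tensors it with line bundles whose restrictions to the fibre run through all of $\Pic^0$. Its relative Fourier-Mukai transform is nonzero. So $\Ext^*(P',a*P)\neq0$ for some $a\in\bA_s$. For general $c\in\bA_s$, both $c*P'$ and $(c+a)*P$ are point objects. They are not orthogonal, so they are isomorphic. Thus $P'\simeq a*P$.

(ii) By (i) the fibres of $\wt N\to\wt B$ are irreducible, which gives the first assertion. The class of $P$ is locally constant on a dense open subset of $\wt N$. So it defines a section of $R^*f_*\Q_\ell$ over a dense open subset of $S_k$, and hence over $S_k$. This section is invariant because $G$ permutes the point objects. It is nonzero by Lemma \ref{supp-lem}(ii). By Lemma \ref{spin-lem} it is annihilated by $H_1(\Sigma_P)$.
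\end{proof}

We will also need to control the image $g(\eta)$ of $b(\eta)$ in $S_k/G$. Fix an ample class $D_0$ on $S/G$.

\begin{lem}\label{degree-lem}
The map $g$ is a rational map $N\dashrightarrow S_k/G$. Its degree on a general line in a general fibre of $\ov N\to Y_k$ is bounded independently of the reduction.
\end{lem}

\begin{proof}
The first assertion means that no inseparable extension of $k'=k(N)$ is needed to define $g$. Extend scalars to $k'$. View the central simple algebra $\cB_k\ot_{\OO_N}k'$ as a module supported at the tautological $k'$-point of $N$. Its image under $\Phi$ is supported over one closed point of $(S/G)_{k'}$, and the endomorphism algebra of this image has centre $k'$. The functions near that point act on the image through the centre of $\cA$, hence through $k'$. So the point is $k'$-rational.

Choose $i$ such that the support of $\KK_{i,k}$ dominates $N$, and put $e=j_i-2n$. Let $\zeta$ be the closure of its cycle in $X_k\times\ov N$. Let $l$ be a general line as in the statement, and let $\delta$ be the degree of $g^*D_0$ on $l$. The cycle $\zeta\cdot l$ is effective. Its components dominating $l$ contribute $\delta\,(\zeta\cdot\mathrm{pt}_N\cdot H^e)$ to the number $\zeta\cdot l\cdot D_0\cdot H^e$, and the other components contribute nonnegatively. Thus
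$$\delta\le\frac{\zeta\cdot l\cdot D_0\cdot H^e}{\zeta\cdot\mathrm{pt}_N\cdot H^e}.$$
By \eqref{deg-eq} the right side equals the same ratio for $\ov\Lambda_i$, since the factors $p^{j_i}$ cancel.
\end{proof}

\section{Classification of the partners}\label{class-sec}

\subsection{The dual fibration}

\begin{prop}\label{dual-prop}
There is a $G$-invariant Lagrangian subscheme $\Sigma\subset\bA$ over $\C$ to which Proposition \ref{moduli-prop}(ii) applies. Let $\Psi:D^b(Y^+)\to D^b(X)$ be the resulting equivalence. After enlarging $R$, for every good reduction and general $\eta$, the complex $\Psi^{-1}P_\eta$ is supported at a single point $\psi(\eta)\in Y_k^+$.
\end{prop}

\begin{proof}
Let $i$ be the inclusion of a fibre of $f$. By Lemma \ref{supp-lem}(ii) and the invariance of $v_k$, we have $i_*v_k=\rho^*\kappa/|G|$. By smooth proper base change, $v_k$ corresponds to a monodromy invariant class $v$ on a complex fibre, and $v$ satisfies the same equation. By Deligne's invariant cycle and semisimplicity theorems, $i_*$ is an injective morphism of Hodge structures on invariant classes. So $v$ is a rational Hodge class, independent of the reduction. Its annihilator is a maximal isotropic subvariation of Hodge structure in $H_1(\bA_s,\Q)$. This defines $\Sigma$, and the reduction of $\Sigma$ has fibre $\Sigma_P$ for general $P$.

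Let $\wt Y^+$ and $\EE$ be as in Proposition \ref{moduli-prop}(i), and consider the induced equivalence on a fibre over $k$. A point of $\Sigma_s$ fixes all the $\EE_y$, so on $\wt Y^+_s$ it acts as tensoring with a line bundle. This gives a homomorphism $\Sigma_s\to\Pic^0(\wt Y_s^+)$. It is injective on points, hence surjective. A twisted coherent sheaf invariant under all of $\Pic^0$ has finite support, as one sees by taking determinants on a curve in the support. So the layers of a general point object correspond to complexes with finite support.

In particular, $p^nv$ is an integer multiple of $\ch(\EE_y)$. This holds for infinitely many $p$, so $v$ itself is an integer multiple of $\ch(\EE_y)$. By Lemma \ref{supp-lem}(ii) we get $\chi(\rho^*\epsilon\ot\EE_y)=\pm1$, as required.

We have shown that $\Psi^{-1}P_\eta$ has finite support. It is an indecomposable module over the monad $\Psi^{-1}\circ\cA_k\circ\Psi$. As in section \ref{unip-sec}, this monad lies in $\UU_{Y^+}$, so it preserves supports. The decomposition of a module according to the points of its support is thus a decomposition of modules. Hence the support is one point.
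\end{proof}

\subsection{Comparison with $Y$}

\begin{lem}\label{const-lem}
After enlarging $R$, for every good reduction the map $\psi$ is constant on the general fibres of $N\to Y_k$.
\end{lem}

\begin{proof}
Otherwise $\psi$, which is a rational map up to Frobenius, sends a general line in such a fibre to a rational curve. This curve lifts to $\wt Y_k^+$. The fibres of $\wt Y^+_k\to S_k$ are abelian varieties, so its image in $S_k$ is again a rational curve. By Lemma \ref{degree-lem} this image has bounded degree, and since $g$ is dominant it passes through a general point. But $S$ is not uniruled, by Lemma \ref{pres-lem}. Maps $\PP^1\to S$ of bounded degree form a scheme of finite type over $R$. So after localizing $R$, the nonconstant ones do not cover a dense subset of any $S_k$.
\end{proof}

\begin{prop}\label{bir-prop}
There is a birational map $Y\dashrightarrow Y^+$ over $\C$ that induces $\psi$ for good reductions.
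\end{prop}

\begin{proof}
The complex $\KK^+=\Psi^{-1}\circ\KK$ is coherent over $\OO_{Y^+}\boxtimes\cB^{op}$. Take those components of its characteristic variety in $Y^+\times T^*Y$ that dominate $T^*Y$. Let $\Gamma\subset Y^+\times Y$ be the closure of their image. Enlarge $R$ so that the nonzero generic degrees of the components of $\Gamma$ over $Y$ and over $Y^+$ are invertible in $R$ and are preserved by reduction.

Take a good reduction. Let $\Gamma'$ be the closure of the graph of the map on $Y_k$ given by Lemma \ref{const-lem}. The support of $\KK^+_k$ in $Y_k^+\times N$ is the union of $\Gamma'\times_{Y_k}N$ and a set that does not dominate $N$. Under the degeneration of section \ref{supp-sec}, this support tends to the characteristic variety. The first part tends to $\Gamma'\times_{Y_k}T^*Y_k$, and the limit of the second part does not dominate $T^*Y_k$. So $\Gamma_k=\Gamma'$. In particular, $\Gamma$ is irreducible. Its degree over $Y$ is a power of $p$ and is invertible in $R$, so it equals $1$.

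Next we compute the degree of $\Gamma$ over $Y^+$. Put $\wt\Gamma=\Gamma_k\times_{Y_k^+}\wt Y_k^+$. The transforms of the point objects lift $\psi$ to a dominant equivariant map from $\wt N$ to $\wt\Gamma$. By Proposition \ref{orbit-prop}(ii), a general fibre $\wt\Gamma_s$ is irreducible, and it has dimension $d$. The orbit of a general point object over $s$ gives maps, rational up to Frobenius,
$$\bA_s/\Sigma_s\dashrightarrow\wt\Gamma_s\to\wt Y_s^+.$$
The target is a torsor under $\bA_s/\Sigma_s$, and the composition has the form $a\mapsto qa+y_0$. So both maps are dominant, and the degree of $\Gamma_k\to Y_k^+$ is a power of $p$. As before, it equals $1$.
\end{proof}

\begin{prop}\label{iso-prop}
This birational map is an isomorphism.
\end{prop}

\begin{proof}
Let $e$ be the dimension of the supports of the sheaves $\Psi\OO_{y^+}$. Put
$$W=\{(x,y)\in X\times Y\ :\ x\in\Supp\Psi\OO_{y^+}\text{ for some }(y^+,y)\in\Gamma\}.$$
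This is an irreducible variety of dimension $n+e$.

Take a good reduction and a general $\eta$. As a complex of $\OO$-modules, a point object over $\eta$ is an iterated extension of shifts of a single sheaf $\EE_y$. Its support is nonempty and invariant under the projection of $\Sigma_s$ to $A_s$, so it is all of $\Supp\EE_y$. Thus $\pi(Z_\eta)=\Supp\Psi\OO_{\psi(\eta)}$. It follows that $Z$ has a component of dimension $2n+e$ whose image is dense in $W_k$. By Lemma \ref{cot-lem}, the fibres of $W_k$ over $X_k$ and over $Y_k$ contain no rational curves. Rational curves specialize to unions of rational curves, so the same is true for $W$.

A proper birational morphism onto a smooth variety that is not an isomorphism contracts a rational curve (Abhyankar; see \cite[VI.1]{Kol}). A rational curve in the fibre of $\Gamma$ over $y^+$ would lie in $W_x$ for every $x\in\Supp\Psi\OO_{y^+}$. So $\Gamma\to Y^+$ is an isomorphism.

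Suppose there is a rational curve in the fibre of $\Gamma$ over $y\in Y$. It lifts to a map $\PP^1\to\wt Y^+$ with nonconstant projection to $S$. By Lemma \ref{pres-lem}(i), the pull-back of $\Supp\EE$ to $\PP^1$ has a section. This section gives a rational curve in $W_y$, a contradiction. So $\Gamma\to Y$ is an isomorphism too.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main-thm}
Let $X$ and $Y$ be smooth projective complex varieties, and assume that $X$ is not uniruled. The following conditions are equivalent:

\noindent
(a) there is a $\C$-linear exact equivalence $D^b(\DD_{X,\lambda})\simeq D^b(\DD_{Y,\mu})$ for some $\lambda\in\Pic(X)\ot\C$ and $\mu\in\Pic(Y)\ot\C$;

\noindent
(b) there is such an equivalence with $\lambda=0$ and $\mu\in\Pic(Y)\ot\Q$;

\noindent
(c) $X$ and $Y$ are dual.
\end{thm}

\begin{proof}
If (a) holds, then $Y\simeq Y^+$ by Proposition \ref{iso-prop}, and $Y^+$ is dual to $X$ by Proposition \ref{dual-prop}. The implication from (c) to (b) is Theorem \ref{conv-thm}, and (b) is a special case of (a).
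\end{proof}

\begin{cor}
Suppose that $X$ is not uniruled and that some tdo's on $X$ and $Y$ are derived equivalent; for example, $D^b(\DD_X)\simeq D^b(\DD_Y)$. Then:

\noindent
(i) $D^b(X)\simeq D^b(Y)$;

\noindent
(ii) $X$ and $Y$ have a common finite \'etale cover;

\noindent
(iii) $X\simeq Y$, provided no finite \'etale cover of $X$ is an abelian scheme of positive relative dimension.
\end{cor}

\begin{proof}
Parts (i) and (ii) follow from Lemma \ref{pres-lem}. Every abelian presentation becomes an abelian scheme after a finite \'etale base change. So in (iii) the presentations have relative dimension zero, and $X\simeq S/G\simeq Y$.
\end{proof}

\end{document}
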